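\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,fullpage}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\HH{{\mathbb H}}
\def\fA{{\mathfrak A}}
\def\fB{{\mathfrak B}}
\def\fL{{\mathfrak L}}
\def\cH{{\mathcal H}}
\def\cS{{\mathcal S}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cR{{\mathcal R}}
\def\al{\alpha}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\de{\delta}
\def\De{\Delta}
\def\si{\sigma}
\def\om{\omega}
\def\Om{\Omega}
\def\eps{\varepsilon}
\def\Id{\operatorname{Id}}
\def\EXP{\operatorname{EXP}}
\def\supp{\operatorname{supp}}
\def\Iso{\operatorname{Iso}}
\def\cut{\operatorname{cut}}
\def\med{\operatorname{med}}

\title{Non-Fock factorizations, and the $L^2$ spaces over
L\'evy processes in Polish groups}
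\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe all factorizations generated by L\'evy processes with values in
Polish groups. Such a factorization has a Fock part, whose dimension is found
from the L\'evy measure as in the vector-valued case, and the remaining
information is never concentrated at a single instant. Conversely, every
stationary factorization over the line with the latter property is generated
by a L\'evy process in the isometry group of the Urysohn space. We treat
separately the homeomorphism group of the circle. Its Brownian motions generate
a continuum of different Hilbert factorizations without nonconstant
multiplicative functionals, and the same is true for every manifold of positive
dimension. This proves a conjecture of Tsirelson and answers questions of
Vershik and Tsilevich.
\end{abstract}

\tableofcontents

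\section{Introduction: the problem and the main results}

\subsection{Subject of the paper}

For every partition of the time axis into intervals, a process with independent
increments splits its probability space into a direct product, and its $L^2$
space into a tensor product. This structure, called a {\it factorization}, was
studied by Araki and Woods \cite{AW66} for Hilbert spaces and by Feldman
\cite{Fe71} for measure spaces. The main theorem of Vershik and Tsilevich
\cite{VT03} states that the Hilbert factorization of a L\'evy process with
values in a vector space is that of a Fock space. It is therefore determined
by a single number, the dimension, which can be read off from the
L\'evy--Khintchin formula.

In \cite[Sect.~1.5]{VT03} the authors ask what remains of this theorem when
the values lie in a noncommutative group. They single out Brownian motions in
the isometry group $\Iso(\mathbb U)$ of the Urysohn space and in homeomorphism
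groups, and also group-valued processes with jumps. We solve this problem for
the class of all Polish groups. Noncommuting increments have to be multiplied
in a definite order, so the base of our factorizations is the real line.

\subsection{Linearizability and black noises}

A process is {\it linearizable} if its factorization is generated by
real-valued L\'evy processes. Brownian motions in Lie groups are linearizable,
and so are Brownian motions in diffeomorphism groups, by the work of Baxendale
\cite{Ba84}. The most general positive results are due to Tsirelson
\cite[Theorems~1.6 and~1.8]{Ts98}, see also \cite[Sect.~8]{Ts04}. They cover
Brownian motions in commutative Polish groups and in groups with a faithful
unitary representation. Tsirelson left open the case of the homeomorphism
group of a manifold, and conjectured that some Polish group carries a
nonlinearizable Brownian motion \cite[Conjecture~1.11]{Ts98}.

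The extreme opposite of a Fock factorization is a {\it black noise}, which has
no additive functionals at all. The first one was built by Tsirelson and
Vershik \cite{TV98}. Later examples come from coalescing and sticky flows (see
\cite{LR04} and \cite[Sect.~7]{Ts04}), from critical percolation \cite{SS11},
and from the directed landscape \cite{HP24}. None of them is defined by a
group-valued process.

\subsection{Flows on the circle}

{\it Our first result is that there are Brownian motions in the homeomorphism
group of the circle which generate black noises. They give a continuum of
Hilbert factorizations that are pairwise nonisomorphic over the fixed base.
The same holds for every manifold of positive dimension}
(Theorem~\ref{th:circle}). Thus Tsirelson's conjecture is true, and
linearizability fails already in dimension one as soon as diffeomorphisms are
replaced by homeomorphisms. The theorem also confirms the expectation,
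expressed in \cite[Sect.~1]{Ts98}, that there is a continuum of black noises.

We approximate a smooth flow by flows with rapidly oscillating coefficients.
These are close to the given flow in law, but almost orthogonal to the linear
functionals of their own driving noise. The Baire theorem then repeats this step
on infinitely many scales. The idea of obtaining a black noise from a cascade
of nonlinear transformations comes from \cite{TV98}, and the operators by which
we recognize and distinguish black noises come from Tsirelson's spectral theory
\cite{Ts98,Ts04}. Warren and Watanabe \cite{WW04} applied that theory to
distinguish the noises of Harris flows. The joint homogenization of several
solutions of a one-dimensional equation was studied, for another purpose, by
Li and Scheutzow \cite{LS11}; for diffusions with infinitely many periodic
scales, see \cite{Ow03}.

\subsection{Arbitrary Polish groups}

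In view of these examples, the Fock property has to be replaced by a weaker
one. Every factorization has a {\it Fock part}, generated by the real-valued
L\'evy processes that it contains. We say that there are {\it no pivotal
instants} over the Fock part if, outside one exceptional set of small
probability, any given event can be decided from the Fock part and the
complement of any sufficiently short interval.

{\it The main result of the paper is that a stationary factorization is
generated by a L\'evy process in a Polish group if and only if it has no
pivotal instants over its Fock part. The group can always be taken to be
$\Iso(\mathbb U)$. The dimension of the Fock part is the number of Gaussian
components plus the number of points in the support of the L\'evy measure.
The factorizations of Brownian motions are described by the same condition,
with the Fock part replaced by the trivial $\si$-field}
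(Theorem~\ref{th:main}).

The dimension formula extends that of \cite{VT03} by a standard martingale
argument. The substance of the theorem is the construction of a group from an
abstract factorization. Its elements are words in pieces of trajectories,
taken up to cancellation, in the spirit of the reduced path group of Hambly
and Lyons \cite{HL10}. The absence of pivotal instants is what makes
cancellation a closed relation.

\subsection{Further development}

Two questions are not settled here. We do not determine which of the
factorizations of Theorem~\ref{th:main} can be realized by homeomorphisms of a
finite-dimensional manifold. Nor do we characterize the groups in which all
L\'evy processes are linearizable.

\subsection{Structure of the paper}

In \S\ref{sect:def} we fix the terminology and prove a lemma on dyadic
orthogonal decompositions. The circle is treated in \S\ref{sect:circle}, and
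arbitrary Polish groups in \S\ref{sect:general}; the proofs in these two
sections are independent of each other. The Appendix contains two auxiliary
facts of a standard nature.

\section{Basic definitions}
\label{sect:def}

\subsection{Factorizations over the line}

Following \cite{Ts98}, we call a stationary measure factorization over the line
a noise. All $\si$-fields contain the null sets.

\begin{definition}
A {\em noise} consists of a Lebesgue probability space $(\Om,\fA,\PP)$,
$\si$-fields $\zeta(s,t)$, $s<t$, which together generate $\fA$, and a group
of automorphisms $T_h$, $h\in\R$, acting strongly continuously in $L^2$, such
that
\begin{itemize}
\item $\zeta(r,s)$ and $\zeta(s,t)$ are independent and generate $\zeta(r,t)$;
\item $f$ is $\zeta(s,t)$-measurable if and only if $f\circ T_h$ is
$\zeta(s+h,t+h)$-measurable.
\end{itemize}
\end{definition}

For a finite union $A$ of intervals, bounded or not, let $\zeta(A)$ be
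generated by the $\zeta(s,t)$ with $(s,t)\subset A$, and let $E_A$ be the
conditional expectation given $\zeta(A)$. The projections $E_A$ commute. By
stationarity, $E_{(-\infty,t)}$ and $E_{(t,\infty)}$ are strongly continuous
in $t$. Hence $\zeta(s,t)$ is generated by the $\zeta(s+\eps,t-\eps)$,
$\eps>0$, and $E_{\R\setminus I}\to\Id$ when an interval $I$ shrinks to a point.

We have $L^2(\fA)=L^2(\zeta(A))\otimes L^2(\zeta(\R\setminus A))$. The
{\it Hilbert factorization} of the noise assigns to $A$ the algebra of all
bounded operators acting in the first factor. A {\it special isomorphism} of
two Hilbert factorizations is a unitary operator which, for every $A$, carries
the algebra of $A$ onto the algebra of the same set $A$.

A vector is {\it factorizable} (a multiplicative functional) if it is a product
vector for every finite partition of $\R$ into intervals $I_j$. The
{\it first chaos} $\cH_1$ consists of the real $h\in L^2$ such that
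$h=\sum_jE_{I_j}h$ for every such partition (the centered additive
functionals). A noise is {\it black} if $\fA$ is nontrivial and $\cH_1=0$.

The {\it Fock factorization of dimension $n$} is the natural factorization of
the boson Fock space $\EXP L^2(\R;K)$, where $K$ is a Hilbert space of
dimension $n\le\infty$. Its factorizable vectors form a total set. We use the
following fact from \cite{VT03}: the $L^2$ spaces over the white noise and over
the Poisson process on $(\R\times Z,dt\times\Pi)$, where $\Pi$ is a
$\si$-finite measure on $Z$, both carry the Fock factorization with
$K=L^2(Z,\Pi)$.

\subsection{L\'evy processes in groups}

Let $G$ be a Polish group with unit $e$. For a $G$-valued process $X_t$,
$t\in\R$, with $X_0=e$, write $X_{s,t}=X_s^{-1}X_t$.

\begin{definition}
A {\em L\'evy process of a noise} is a process $X$ with right-continuous paths
having left limits, such that $X_{s,t}$ is $\zeta(s,t)$-measurable and
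$X_{s,t}\circ T_h=X_{s+h,t+h}$ a.s. It is a {\em Brownian motion} if its paths
are continuous. It {\em generates} the noise if each $\zeta(s,t)$ is generated
by the $X_{u,v}$, $s\le u\le v\le t$. The {\em Fock part} of a noise is the
$\si$-field $\fL$ generated by all its real-valued L\'evy processes.
\end{definition}

Every process with stationary independent increments and paths as above
generates a noise on its path space. A continuous injective homomorphism of
Polish groups is a Borel isomorphism onto its image, so applying it to a process
does not change the noise.

The {\it jumps} of $X$ are $\De X_t=X_{t-}^{-1}X_t$. If the closure of a Borel
set $C\subset G$ does not contain $e$, then the number $n^C_{s,t}$ of jumps in
$(s,t]$ that belong to $C$ is a Poisson process of the noise. Denote its rate by
$\Pi(C)$. For disjoint sets $C$ these processes have no common jumps, and hence
are independent. Thus the points $(t,\De X_t)$ with $\De X_t\ne e$ form an
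$\fL$-measurable Poisson process with mean measure $dt\times\Pi$. We call the
$\si$-finite measure $\Pi$ on $G\setminus\{e\}$ the {\it L\'evy measure} of $X$.

\subsection{On dyadic orthogonal decompositions}

Let $\cD_n$ be the set of dyadic intervals of length $2^{-n}$ in $(0,1)$, and
let $L^2_0$ denote the functions with zero mean. Then
$$
L^2(\zeta(0,1))=\bigoplus_{A\subset\cD_n}V_A,\qquad
V_A=\bigotimes_{I\in A}L^2_0(\zeta(I)).
$$
Let $N_n$ be the operator that multiplies $V_A$ by $\#A$, and let $P_n$ be the
projection onto its eigenspace with eigenvalue one. These operators are linear
combinations of conditional expectations with universal coefficients, so they
all commute. The $N_n$ increase with $n$, and the $P_n$ decrease. The next
lemma is a form of known facts about black noises \cite{TV98,Ts04}.

\begin{lemma}\label{l:black}
Assume that $P_n\to0$ strongly. Then

{\rm(i)} $\cH_1=0$;

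{\rm(ii)} $\rho^{N_n}f\to\E f$ for all $f\in L^2(\zeta(0,1))$ and $0<\rho<1$;

{\rm(iii)} every factorizable vector is a constant.
\end{lemma}

\begin{proof}
(i) If $h\in\cH_1$, then $E_{(0,1)}h$ is fixed by all $P_n$, so it vanishes. By
stationarity and additivity, $E_{(-j,j)}h=0$ for all integers $j>0$.

(ii) The increasing sequence $N_n$ has a joint spectral decomposition, and its
limit vanishes only on the constants. If (ii) fails, there are therefore
$p\ge1$, $n_0$, and $v\ne0$ with $N_nv=pv$ for all $n\ge n_0$. We may take
$v\in V_A$, where $A\subset\cD_{n_0}$ and $\#A=p$. On $V_A$ the operator $N_n$
is a sum of $p$ operators acting in the separate factors, each of them at least
$\Id$. So $v$ is fixed by the tensor product of the restrictions of $P_n$ to
these factors. This product tends to zero, a contradiction.

(iii) Let $v$ be a factorizable unit vector, and let $v_I$ be its normalized
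factor over an interval $I$. The quantity
$c(I)=|\E v_I|^2=\|E_{\R\setminus I}v\|^2$ is multiplicative in $I$ and tends
to one when $I$ shrinks to a point. By compactness, $c(0,1)>0$. Now
$$
\bigl(\rho^{N_n}v_{(0,1)},v_{(0,1)}\bigr)
=\prod_{I\in\cD_n}\bigl(\rho+(1-\rho)c(I)\bigr)\ge c(0,1)^{1-\rho},
$$
and the left-hand side tends to $c(0,1)$ by (ii). Hence $c(0,1)=1$, and in the
same way $c(j,j+1)=1$ for all $j$. Thus $v$ is independent of every
$\zeta(-j,j)$, so it is a constant.
\end{proof}

\section{Black noises generated by flows on the circle}
\label{sect:circle}

Let $\HH$ be the group of increasing homeomorphisms $g$ of $\R$ with
$g(x+1)=g(x)+1$, that is, of lifts of orientation-preserving homeomorphisms of
the circle. In a product of maps, the left factor is applied first. With the
topology of uniform convergence, $\HH$ is a Polish group.

\begin{theorem}\label{th:circle}
Let $G$ be either $\HH$ or the homeomorphism group, with the compact-open
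topology, of a second countable manifold of positive dimension. There is a
family of Brownian motions in $G$, of the cardinality of the continuum, with
the following properties. Each of them generates a black noise whose only
factorizable vectors are the constants. No two of the corresponding Hilbert
factorizations are specially isomorphic.
\end{theorem}

It suffices to consider $\HH$. Indeed, identify $\R$ with $(0,1)$, so that
$\HH$ acts on $[0,1]$ fixing the endpoints. Let it act along the radii of a
closed coordinate ball of the manifold, and trivially outside the ball. This is
a continuous injective homomorphism of $\HH$ into the homeomorphism group.

\subsection{Smooth flows and their limits}

Let $\si>0$ and $b$ be smooth functions of period one, and let $B$ be a standard
Wiener process. The solutions $Y_t(x)$ of the It\^o equation
\begin{equation}\label{sde}
dY_t=\si(Y_t)\,dB_t+b(Y_t)\,dt,\qquad Y_0=x,
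\end{equation}
form a flow of diffeomorphisms, which is a Brownian motion in $\HH$ (see
\cite[Ch.~4]{Ku90}). Let $\cS$ be the set of laws of all such flows on
$C([0,1],\HH)$, and let $\overline\cS$ be its weak closure in the space of all
probability measures on $C([0,1],\HH)$. Then $\overline\cS$ is a Polish space.
It has no isolated points, since one can add a small constant to $b$.

Independence and stationarity of increments are preserved by weak limits. So
each $\mu\in\overline\cS$ extends, by concatenation of independent copies, to a
Brownian motion in $\HH$, and thus defines a noise.

A {\it test functional} is a function
\begin{equation}\label{test}
f=\phi\bigl(Y_{t_1}(x_1),\ldots,Y_{t_r}(x_r)\bigr),
\end{equation}
where $\phi\in C_c^\infty(\R^r)$ is real and $t_j\in[0,1]$ are dyadic. Taking
rational $x_j$, and $\phi$ from a countable uniformly dense set, we obtain a
sequence $f_1,f_2,\ldots$ of test functionals that is total in
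$L^2(\mu)=L^2(\zeta(0,1))$ for every $\mu\in\overline\cS$. Put
$$
q(\mu,f)=\inf_n\|P_nf\|_\mu^2=\lim_n\|P_nf\|_\mu^2 .
$$

\begin{lemma}\label{l:cont}
Let $f$ be a test functional, and let $0<\rho<1$.

{\rm(i)} The quantities $\|P_nf\|_\mu^2$ and $(\rho^{N_n}f,f)_\mu$ are
continuous in $\mu\in\overline\cS$. In particular, $q(\cdot,f)$ is upper
semicontinuous.

{\rm(ii)} If $\mu\in\cS$ and $f=\sum_pf^{(p)}$ is the Wiener--It\^o
decomposition with respect to $B$, then $q(\mu,f)=\|f^{(1)}\|^2$, and
$(\rho^{N_n}f,f)_\mu\ge\sum_p\rho^p\|f^{(p)}\|^2$ for all $n$.
\end{lemma}

\begin{proof}
Let $A\subset(0,1)$ be a finite union of dyadic intervals. For large $k$, the
functional $f$ is a bounded continuous function of the increments over the
intervals of $\cD_k$. We have $\|E_Af\|^2=\E f\tilde f$, where $\tilde f$ is
computed after the increments outside $A$ have been replaced by independent
copies. This is the integral of a bounded continuous function with respect to
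a finite power of the law of $Y_{2^{-k}}$. So it is continuous in $\mu$, which
gives (i).

For $\mu\in\cS$, the flow on any interval is a function of the increments of $B$
on that interval. Hence $E_A$, $N_n$, and $P_n$ are the restrictions of the
corresponding operators for the noise of $B$. There $N_n$ multiplies the kernel
of a $p$-fold stochastic integral, at the point $(s_1,\ldots,s_p)$, by the number
of intervals of $\cD_n$ that meet $\{s_1,\ldots,s_p\}$. This number increases to
$p$ almost everywhere, and (ii) follows.
\end{proof}

\subsection{Homogenization}

Fix $a>0$ and smooth functions $b$ and $\si>0$ of period one, with
$\int_0^1\si^{-2}dx=1$. Put $\kappa=\int_0^1\si^{-1}dx$. Note that $\kappa$ can
be made arbitrarily small, by concentrating the density $\si^{-2}$ on a short
interval.

\begin{lemma}\label{l:homog}
Let $\mu$ be the law of the flow $dY=a\,dB+b(Y)\,dt$, and for $m=1,2,\ldots$ let
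$\mu_m$ be the law of the flow
\begin{equation}\label{osc}
dY=a\si(mY)\,dB+b(Y)\,dt.
\end{equation}
Then $\mu_m\to\mu$. For every test functional $f$ we have
$\limsup_mq(\mu_m,f)\le C\kappa^2$, where $C$ depends only on $a$, $b$, and $f$.
\end{lemma}

\begin{proof}
We suppress the index $m$ in the notation for processes. By
Lemma~\ref{l:aver} of the Appendix, for each $t>0$,
\begin{equation}\label{aver}
\E\,\si^2(mY_t(x))\to1,\qquad \E\,\si(mY_t(x))\to\kappa
\qquad\text{uniformly in }x.
\end{equation}

{\it Step 1: the effective noise.} Let $\bar b=\max|b|$. Let $Z$ solve
(\ref{osc}) with the same $B$, with the constant drift $\bar b$, and with
$Z_0=0$. Put $M_t=a\int_0^t\si(mZ_s)\,dB_s$. Apply the first relation in
(\ref{aver}) to the equation for $Z$. By the Markov property,
$$
\E\bigl(\si^2(mZ_s)-1\bigr)\bigl(\si^2(mZ_{s'})-1\bigr)\to0
\qquad\text{for }s<s'.
$$
By dominated convergence, $\langle M\rangle_t\to a^2t$ in $L^2$. Hence the
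continuous martingale $M$ converges in law to $aB$ in $C[0,1]$.

{\it Step 2: all points are driven by the same effective noise.} Fix $x$, write
$Y_t=Y_t(x)$, and consider the martingale
$R_t=a\int_0^t\si(mY_s)\,dB_s-M_t$. For every integer $k$, the process $Z+k/m$
solves the same equation as $Z$. Given $s$, choose $k$ so that
$Y_s\le Z_s+k/m<Y_s+1/m$. Since $b\le\bar b$, the comparison theorem
\cite[Ch.~VI, Theorem~1.1]{IW89} gives $Y_t\le Z_t+k/m$ for $t\ge s$. Therefore
$Y_t-Y_s\le Z_t-Z_s+1/m$, and
$$
R_t-R_s\le\frac1m+2\bar b\,(t-s).
$$
Let $D$ be the increment of $R$ over an interval of length $1/m$. It has zero
mean and is bounded above by $(1+2\bar b)/m$, so $\E|D|=O(m^{-1})$. Since $\si$
is bounded, $\E D^4=O(m^{-2})$. H\"older's inequality gives
$$
\E D^2\le(\E|D|)^{2/3}(\E D^4)^{1/3}=O(m^{-4/3}).
$$
Summing over $m$ intervals and using Doob's inequality, we obtain
$\E\sup_{t\le1}R_t^2=O(m^{-1/3})$.

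{\it Step 3: convergence of the flows.} For $w\in C[0,1]$, let $\Phi_t(x;w)$ be
the solution of $\Phi_t=x+w_t+\int_0^tb(\Phi_s)\,ds$, and put
$\ell=\exp\max|b'|$. The map $w\mapsto\Phi(w)$ is continuous from $C[0,1]$ to
$C([0,1],\HH)$, and $\Phi_t(\cdot\,;w)$ is $\ell$-Lipschitz. Since
$Y_t(x)=\Phi_t(x;M+R)$, Gronwall's lemma and Step~2 give, for each $x$,
$$
\sup_{t\le1}|Y_t(x)-\Phi_t(x;M)|\le\ell\sup_{t\le1}|R_t|\to0
\qquad\text{in probability}.
$$
Both flows are increasing in $x$ and commute with the unit translation. So the
supremum of the left-hand side over all $x$ exceeds its maximum over
$x\in\{0,1/j,\ldots,1\}$ by at most $\ell/j$. Thus the uniform distance between
$Y$ and $\Phi(M)$ tends to zero in probability. By Step~1, $\mu_m$ converges to
the law of $\Phi(aB)$, which is $\mu$.

{\it Step 4: the first chaos.} Let $f$ be given by (\ref{test}). The kernel of
$f^{(1)}$ is $k(t)=\E D_tf$, where $D_t$ is the Malliavin derivative. For $t<u$
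we have (see \cite[Sect.~2.2]{Nu06})
$$
D_tY_u(x)=a\si(mY_t(x))\;{\mathcal E}_{t,u}\;\exp\int_t^ub'(Y_s(x))\,ds,
$$
where ${\mathcal E}_{t,u}$ is the stochastic exponential of
$\int_t^uam\si'(mY_s(x))\,dB_s$. This exponential is positive, and its
conditional mean given the past up to time $t$ is one. Consequently,
$$
|k(t)|\le a\ell\sum_j\max|\partial_j\phi|\cdot\E\,\si(mY_t(x_j)).
$$
By Lemma~\ref{l:cont}, $q(\mu_m,f)=\int_0^1k(t)^2dt$. The second relation in
(\ref{aver}) and dominated convergence complete the proof.
\end{proof}

\subsection{Disappearance of the first chaos}

\begin{proposition}\label{p:generic}
Let $\cB$ be the set of those $\mu\in\overline\cS$ for which $Y_1(0)$ is not a
constant and $P_n\to0$ strongly. Then $\cB$ is a dense $G_\de$ subset of
$\overline\cS$.
\end{proposition}

\begin{proof}
For a test functional $f$ and $\eps>0$, the set $\{\mu:q(\mu,f)<\eps\}$ is open
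by Lemma~\ref{l:cont}. By Lemma~\ref{l:homog} with a sufficiently small
$\kappa$, its closure contains every flow (\ref{sde}) with a constant diffusion
coefficient.

An arbitrary flow (\ref{sde}) is conjugate to one with a constant diffusion
coefficient by the diffeomorphism $\psi(x)=a\int_0^xdy/\si(y)$, where $a$ is
chosen so that $\psi\in\HH$. Conjugation by $\psi$ is a homeomorphism of
$\overline\cS$. It does not change the noise, and it permutes the test
functionals. Hence each set $\{q(\cdot,f)<\eps\}$ has all of $\cS$ in its
closure, so it is dense.

The set of laws for which $Y_1(0)$ is not a constant is open and contains $\cS$.
Its intersection with the sets $\{q(\cdot,f_j)<1/k\}$, $j,k\ge1$, is $\cB$, and
the Baire theorem applies.
\end{proof}

By Lemma~\ref{l:black}, each $\mu\in\cB$ generates a black noise with no
factorizable vectors other than the constants.

\smallskip\noindent{\bf Remark.} In particular, every smooth flow (\ref{sde}) is
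a limit of black ones. The projection of a Brownian motion in $\HH$ to the
circle $\R/\mathbb Z$ generates the same noise, because continuous paths have
unique lifts.

\subsection{Nonisomorphic factorizations}

\begin{proof}[End of the proof of Theorem~\ref{th:circle}]
Let $O_k$ be the set of pairs $(\mu,\nu)\in\overline\cS\times\overline\cS$ for
which there are $n$ and $\rho\in(0,1)$ such that
$$
\bigl((\Id-\rho^{N_n})f_j,f_j\bigr)_\mu<\frac1k,\qquad
\bigl((\rho^{N_n}-\E)f_j,f_j\bigr)_\nu<\frac1k,\qquad j=1,\ldots,k.
$$
This set is open by Lemma~\ref{l:cont}(i). It contains $\cS\times\cB$: first
choose $\rho$ by Lemma~\ref{l:cont}(ii), and then $n$ by
Lemma~\ref{l:black}(ii). Hence $O=(\cB\times\cB)\cap\bigcap_kO_k$ is a dense
$G_\de$ set. By Mycielski's theorem \cite[Theorem~19.1]{Ke95}, for such a subset
of the square of a perfect Polish space there is a Cantor set all of whose pairs
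of distinct points lie in it. So it remains to prove that the factorizations of
$\mu$ and $\nu$ are not specially isomorphic when $(\mu,\nu)\in O$.

Let $n_k,\rho_k$ be the parameters for $O_k$, and put $U_k=\rho_k^{N_{n_k}}$.
Since $\E\le U_k\le\Id$, we have $U_k\to\Id$ strongly in $L^2(\mu)$ and
$U_k\to\E$ strongly in $L^2(\nu)$. A special isomorphism sends the function $1$
to a factorizable vector, hence to a constant. Now $E_A$ is the projection onto
the closure of the orbit of $1$ under the algebra of $A$. So the isomorphism
intertwines all $E_A$, and therefore all $U_k$. It follows that $\Id=\E$ in
$L^2(\nu)$, which is impossible, since $Y_1(0)$ is not a constant.
\end{proof}

\section{Factorizations generated by L\'evy processes in arbitrary Polish groups}
\label{sect:general}

Throughout this section, $\fB$ is either the Fock part $\fL$ or the trivial
$\si$-field.

\begin{definition}\label{def:piv}
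A noise has {\em no pivotal instants over $\fB$} if for every event $A$ and
every $\eps>0$ there are $\de>0$ and an event $K$ with $\PP(K)>1-\eps$ such that
the following holds. For every interval $I$ of length at most $\de$, there is
an event $A_I\in\zeta(\R\setminus I)\vee\fB$ with $A\cap K=A_I\cap K$ a.s.
\end{definition}

For a single short interval such an approximation exists in every noise. The
point of the definition is that one event $K$ serves all intervals.

\begin{theorem}\label{th:main}
1) Let a noise be generated by a L\'evy process in a Polish group, with L\'evy
measure $\Pi$. Then $\fL$ coincides with the $\si$-field generated by $\cH_1$. It
is generated by the Poisson process of jumps together with $d\le\infty$ Wiener
processes, independent of each other and of the jumps. The space $L^2(\fL)$
carries the Fock factorization of dimension $d+\#\supp\Pi$.

2) For an arbitrary noise, the following conditions are equivalent:
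\begin{itemize}
\item[\rm(a)] it is generated by a L\'evy process in some Polish group;
\item[\rm(b)] it is generated by a L\'evy process in $\Iso(\mathbb U)$, and also
by one in the homeomorphism group of the Hilbert cube;
\item[\rm(c)] it has no pivotal instants over $\fL$.
\end{itemize}

3) The same equivalence holds with Brownian motions in {\rm(a)} and {\rm(b)},
and with the trivial $\si$-field in {\rm(c)}.
\end{theorem}

By the theorems of Uspenskij \cite{Us86,Us90}, every Polish group is isomorphic
to a topological subgroup of each of the two groups in (b). So (a) and (b) are
equivalent. We prove part 1) in Sect.~\ref{sect:fockpart}, the implication
(a)$\Rightarrow$(c) in Sect.~\ref{sect:nec}, and the converse in
Sects.~\ref{sect:pieces} and~\ref{sect:group}. Parts 2) and 3) are treated
together.

\subsection{The Fock part}
\label{sect:fockpart}

For $f\in L^2$, let $f_t$ be the right-continuous version of the martingale
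$E_{(-\infty,t)}f$. We claim that its jumps have the form
\begin{equation}\label{jumps}
f_t-f_{t-}=F(t,\De X_t),
\end{equation}
where $F(t,g)$ is a predictable random function with $F(t,e)=0$. First let
$f=\phi(X_{t_0,t_1},\ldots,X_{t_{r-1},t_r})$, where $\phi$ is bounded and
continuous. For $t\in[t_{j-1},t_j]$, the variable $f_t$ is a continuous function
of $t$, of $X_{t_{j-1},t}$, and of the preceding $j-1$ increments. This gives
(\ref{jumps}). By the compensation formula \cite[Ch.~II]{JS03},
$$
\E\iint F^2\,dt\,d\Pi=\E\sum_t(f_t-f_{t-})^2\le\E f^2,
$$
so the claim extends to all $f\in L^2$ by density.

The compensated integrals over the jumps of $X$ form a subspace of $\cH_1$. Let
$\cH_1^c$ be its orthogonal complement in $\cH_1$, and let $h\in\cH_1^c$. The
variables $h_t-h_s=E_{(s,t)}h$ and $n^C_{s,t}-(t-s)\Pi(C)$ are orthogonal and
jointly independent of $\zeta(-\infty,s)$. Hence the predictable covariation of
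these two martingales vanishes. It equals $\int\!\int_CF\,d\Pi\,dt$, where $F$
corresponds to $h$. Letting $C$ run over a countable generating family, we get
$F=0$. Thus $h_t$ is a continuous process with independent increments.

It follows that $\cH_1^c$ is a Gaussian space independent of the jumps of $X$.
The projections $E_{(-\infty,t)}$ form a resolution of the identity in
$\cH_1^c$, which is translated by the $T_h$. By the Stone--von Neumann theorem,
$\cH_1^c=L^2(\R;K)$ for some Hilbert space $K$, with these operators acting by
cutoffs and shifts. An orthonormal basis of $K$ gives $d=\dim K$ independent
Wiener processes of the noise.

These processes and the jumps generate the same $\si$-field as $\cH_1$, and it
is contained in $\fL$. The reverse inclusion follows from the L\'evy--It\^o
decomposition of a real-valued L\'evy process. Finally, $L^2(\fL)$ is the tensor
product of the $L^2$ spaces over the Wiener processes and over the jumps. By
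\cite{VT03}, it is a Fock space of dimension $d+\dim L^2(\Pi)=d+\#\supp\Pi$.
\qed

\subsection{Absence of pivotal instants}
\label{sect:nec}

Let $X$ generate the noise. Take $\fB=\fL$ in general, and the trivial
$\si$-field if $X$ is continuous. Call a bounded random variable $f$ {\it good}
if for every $\eps>0$ there are $\de>0$ and an event $K$ with $\PP(K)>1-\eps$
such that, for every interval $I$ of length at most $\de$, some
$\zeta(\R\setminus I)\vee\fB$-measurable $f_I$ satisfies $|f-f_I|\le\eps$ on $K$.

We must show that all indicators are good; then we take $\eps<1/2$ and
$A_I=\{f_I>1/2\}$. Good variables form an algebra, and a bounded limit in
probability of good variables is good. So it suffices to consider
$f=\phi(X_{a,b})$ with $\phi$ bounded and continuous.

Fix a metric on $G$. Let $J_{s,t}$ be the earliest of the jumps in $(s,t]$ that
are farthest from $e$, and let $J_{s,t}=e$ if there are no jumps. This variable
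is $\fB$-measurable. For every path,
\begin{equation}\label{unif}
X_sJ_{s,t}X_t^{-1}\to e\qquad\text{as }t-s\to0,\text{ uniformly in }
a\le s<t\le b.
\end{equation}
Indeed, it is enough to check this for sequences $s_n<t_n$ that tend to a point
$u$ and satisfy, for all $n$, the same one of the conditions $t_n<u$,
$s_n<u\le t_n$, $u\le s_n$. In the middle case, $X_{s_n}\to X_{u-}$,
$X_{t_n}\to X_u$, and $J_{s_n,t_n}\to\De X_u$. In the other two cases, $X_{s_n}$
and $X_{t_n}$ have a common limit, and $J_{s_n,t_n}\to e$.

Enlarging $I$ slightly, we may assume that it is open on the left, closed on the
right, and has rational endpoints. If $I\cap(a,b]=(s,t]$, put
$f_I=\phi(X_{a,s}J_{s,t}X_{t,b})$; if the intersection is empty, put $f_I=f$.
By (\ref{unif}), $\sup_{|I|\le\de}|f-f_I|\to0$ a.s.\ as $\de\to0$. Hence $f$ is
good. \qed

\subsection{Pieces of trajectories. Gluing}
\label{sect:pieces}

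From now on we assume that the noise has no pivotal instants over $\fB$.

\subsubsection*{The space of trajectories}

By separability, $\fL$ is generated by countably many real-valued L\'evy
processes of the noise. If $\fB=\fL$, collect them into one process $L$ with
values in $\R^\N$. If $\fB$ is trivial, put $L=0$.

For each rational $r>0$, choose countably many $[0,1]$-valued variables $f$
generating $\zeta(0,r)$. For each of them and each rational $r'>0$, the process
$$
u\mapsto\frac1{r'}\int_u^{u+r'}f\circ T_v\,dv
$$
is stationary and continuous, and its value at $u$ tends to $f\circ T_u$ in
$L^2$ as $r'\to0$. Enumerate these processes as $\eta_k$, and let $r_k$ be the
corresponding number $r+r'$. Then $\eta_k(u)$ is $\zeta(u,u+r_k)$-measurable,
and
\begin{equation}\label{gen}
\zeta(s,t)\text{ is generated by the }\eta_k(u)\text{ with }
[u,u+r_k]\subset(s,t).
\end{equation}

We may therefore assume that $\Om$ is the Polish space of pairs $\om=(\eta,L)$,
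where $\eta\in C(\R,[0,1]^\N)$ and $L$ lies in the Skorokhod space
$D(\R,\R^\N)$. Only the increments of $L$ matter, and we normalize it by
$\int_0^1L(t)\,dt=0$. The $T_h$ become the shifts $\om\mapsto\om(\cdot+h)$,
followed by this normalization, and their action is jointly continuous. Recall
that $L_m\to L$ in $D(\R,\R^\N)$ if there are increasing homeomorphisms
$\lambda_m$ of $\R$ such that $\lambda_m(t)\to t$ and $L_m\circ\lambda_m\to L$
locally uniformly.

\subsubsection*{Pieces}

To keep track of jumps at the endpoints of intervals, we use {\it cuts}. A cut
is a symbol $t^-$ or $t^+$, standing for the position just before or just after
the instant $t$, which is called its {\it location}. Cuts are ordered by
location, and $t^-<t^+$. In the order topology, every bounded sequence of cuts
has a convergent monotone subsequence. If we put $L(t^-)=L(t-)$ and
$L(t^+)=L(t)$, then $L$ becomes a continuous function of the cut. We write
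$\med$ for the middle one of three cuts.

\begin{definition}
Let $\al\le\beta$ be cuts with locations $a\le b$. The {\em piece}
$\om[\al,\beta]$ of a trajectory $\om=(\eta,L)$ is the point
$\bigl(a,b,(w_k\eta_k)_k,\Lambda\bigr)$ of the Polish space
$\R^2\times C(\R,\R^\N)\times D(\R,\R^\N)$, where
$$
w_k(u)=\max\bigl(0,\min(u-a,\,b-r_k-u)\bigr),\qquad
\Lambda(u)=L(\med(\al,u^+,\beta))-L(\al).
$$
The piece is {\em void} if $a=b$ and $\Lambda=0$.
\end{definition}

Thus a piece records $a$ and $b$, the increments of $L$ between $\al$ and
$\beta$, and the values $\eta_k(u)$ with $[u,u+r_k]\subset(a,b)$. By
(\ref{gen}), the random piece $\om[s^+,t^+]$ generates $\zeta(s,t)$. For cuts
$\ga\le\ga'$, the piece $\om[\med(\al,\ga,\beta),\med(\al,\ga',\beta)]$ depends
only on $\om[\al,\beta]$, $\ga$, and $\ga'$. We call it the {\it restriction} of
$\om[\al,\beta]$ to $[\ga,\ga']$.

\begin{lemma}\label{l:compact}
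For fixed $\om$, the piece $\om[\al,\beta]$ is continuous in $(\al,\beta)$.
Further, let $\om_m\to\om$, and let $\al_m^0\le\ldots\le\al_m^p$ be cuts located
in $[-n,n]$. Then there are cuts $\al^0\le\ldots\le\al^p$ located in $[-n,n]$
such that, along a subsequence, $\om_m[\al_m^i,\al_m^j]\to\om[\al^i,\al^j]$ for
all $i\le j$.
\end{lemma}

\begin{proof}
If $\al$ or $\beta$ is moved, then $\Lambda$ changes in each coordinate by at
most twice the oscillation of $L$ between the old and the new cut. Since $L$ is
a continuous function of the cut, $\Lambda$ depends continuously on
$(\al,\beta)$, even in the uniform topology. The other components of a piece
depend continuously on $\eta$, $a$, and $b$. This proves the first claim.

For the second one, take $\lambda_m$ as in the definition of the convergence
$L_m\to L$. Pass to a subsequence along which the cuts $\lambda_m^{-1}(\al_m^i)$
converge, and call the limits $\al^i$. The locations of the $\al_m^i$ tend to
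that of $\al^i$. The last component of $\om_m[\al_m^i,\al_m^j]$, composed with
$\lambda_m$, is the function $\Lambda$ built from $L_m\circ\lambda_m$ and the
cuts $\lambda_m^{-1}(\al_m^i)$, $\lambda_m^{-1}(\al_m^j)$. By the above, it
converges uniformly to the last component of $\om[\al^i,\al^j]$.
\end{proof}

The next lemma is the only place where the hypothesis on the noise is used.

\begin{lemma}[gluing]\label{l:glue}
There is a shift-invariant Borel set $\Om_1$ of full measure with the following
property. If $\om,\om'\in\Om_1$ and $\al\le\beta\le\ga$, then the equalities
$\om[\al,\beta]=\om'[\al,\beta]$ and $\om[\beta,\ga]=\om'[\beta,\ga]$ imply
$\om[\al,\ga]=\om'[\al,\ga]$.
\end{lemma}

\begin{proof}
Fix $k$, rational numbers $u$ and $y$, and a bounded open interval
$V\supset[u,u+r_k]$ with rational endpoints. Apply Definition~\ref{def:piv} to
$A=\{\eta_k(u)>y\}\in\zeta(V)$ with $\eps=2^{-n}$. We obtain $\de_n$, $K_n$, and
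events $A_{n,I}$, where $I$ runs over the open intervals with rational endpoints
and length at most $\de_n$.

These events can be localized to $V$. Indeed, $\Om$ is, $\bmod0$, the product of
the spaces corresponding to $\zeta(V)$ and $\zeta(\R\setminus V)$. The event $A$
depends only on the first coordinate, and the increments of $L$ outside $V$ only
on the second. By Fubini's theorem, we can fix the second coordinate so that the
section of $K_n$ has probability greater than $1-2^{-n}$, and the countably many
identities $A\cap K_n=A_{n,I}\cap K_n$ hold a.s.\ for the sections. In view of
(\ref{gen}), we may thus assume that $A_{n,I}$ is a Borel set determined by the
increments of $L$ in $V$ and by the values $\eta_j(v)$ with
$[v,v+r_j]\subset V\setminus I$. Removing a null set from $K_n$, we make it Borel
and make the identities hold exactly.

By the Borel--Cantelli lemma, almost every $\om$ lies in $K_n$ for all large $n$.
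Let $\Om_0$ be the set of full measure on which this is true for every choice of
$k,u,y,V$.

Let $\om,\om'\in\Om_0$ satisfy the two equalities, and let $a,b,c$ be the
locations of $\al,\beta,\ga$. The increments of $L$ and $L'$ between $\al$ and
$\ga$ agree by additivity. Let $[u,u+r_k]\subset(a,c)$ with $u$ rational, and
choose $V$ with closure in $(a,c)$. Given a rational $y$, take $n$ with
$\om,\om'\in K_n$, and take $I$ containing $b$. The data that determine $A_{n,I}$
are the same for $\om$ and $\om'$. Hence $\om\in A$ if and only if $\om'\in A$.
Since $y$ is arbitrary, $\eta_k(u)=\eta'_k(u)$. By continuity in $u$, we get
$\om[\al,\ga]=\om'[\al,\ga]$.

Finally, let $\Om_1$ consist of the $\om$ such that $T_h\om\in\Om_0$ for almost
all $h$. This set is Borel, invariant, and of full measure. Any two of its points
are moved into $\Om_0$ by a common shift, so it has the required property.
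\end{proof}

\subsection{The group of pieces}
\label{sect:group}

Choose increasing nonempty compact sets $Q'_n\subset\Om_1$ with
$\PP(Q'_n)\to1$, and put
$$
Q_n=\{T_h\om:\ \om\in Q'_n,\ |h|\le n\},\qquad
S_n=\{\om[\al,\beta]:\ \om\in Q_n,\ \al,\beta\text{ located in }[-n,n]\}.
$$
The $Q_n$ are compact, and their union is an invariant subset of $\Om_1$ of full
measure. From now on, all trajectories are taken from this union. The $S_n$ are
compact by Lemma~\ref{l:compact}.

Let $F$ be the free group on the nonvoid pieces in $\bigcup_nS_n$; a void piece
stands for the unit. A finite set $C$ of cuts divides the line into {\it cells}.
Let $\cut_C$ be the endomorphism of $F$ that replaces each piece by the product
of its restrictions to the cells, in increasing order. If $C\subset C'$, then
$\cut_{C'}(\cut_Cw)=\cut_{C'}w$. So the kernels increase with $C$, and
$$
\cR=\bigcup_C\ker\cut_C
$$
is a normal subgroup of $F$. Taking $C=\{\beta\}$, we see that
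\begin{equation}\label{concat}
\om[\al,\beta]\,\om[\beta,\ga]=\om[\al,\ga]\qquad\text{in }F/\cR.
\end{equation}

The key fact is that the number of cuts needed to cancel a word is bounded in
terms of its length.

\begin{lemma}\label{l:cancel}
Let $w=\pi_1^{e_1}\cdots\pi_r^{e_r}\in\cR$, where $\pi_i=\om_i[\al_i,\beta_i]$
and $e_i=\pm1$. Then each $[\al_i,\beta_i]$ can be divided into $2r$ consecutive
parts, possibly empty, so that $w$ becomes trivial in $F$ when each $\pi_i$ is
replaced by the product of the corresponding pieces of $\om_i$.
\end{lemma}

\begin{proof}
Take $C$ with $\cut_Cw=1$. Enlarge it so that it contains all $\al_i,\beta_i$,
and contains both $t^-$ and $t^+$ whenever it contains one of them. The cells are
then single instants and open intervals, and a piece over a cell determines that
cell.

The word $\cut_Cw$ consists of $r$ blocks. The letters of the $i$th block are the
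nonvoid pieces of $\om_i$ over the cells in $[\al_i,\beta_i]$, with exponent
$e_i$. They come in increasing order if $e_i=1$, and in decreasing order
otherwise. Since the word is trivial in a free group, its letters admit a
noncrossing pairing in which paired letters are mutually inverse. Paired letters
lie over the same cell, and belong to blocks with opposite exponents.

Suppose that blocks $i$ and $j$ contain paired letters. Let $J_{ij}$ be the
interval from the first to the last cell over which they are paired. Consider a
letter of block $i$ over an intermediate cell. Since the pairing is noncrossing,
its partner is enclosed between the two extreme pairs, so it belongs to block $i$
or block $j$. It must be the letter of block $j$ over the same cell. The same
holds with $i$ and $j$ exchanged. Therefore, over every cell in $J_{ij}$, the
pieces of $\om_i$ and $\om_j$ are either paired or both void; in both cases they
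are equal. By Lemma~\ref{l:glue}, the pieces of $\om_i$ and $\om_j$ over the
whole of $J_{ij}$ are equal.

For fixed $i$ there are at most $r-1$ intervals $J_{ij}$. They have no common
cells, since every letter of block $i$ over $J_{ij}$ is paired with block $j$.
The at most $r$ remaining parts of $[\al_i,\beta_i]$ carry no letters, so the
pieces over them are void. Merging the letters over each $J_{ij}$ into one, we
obtain a word that again has a noncrossing pairing of mutually inverse letters.
This word is trivial.
\end{proof}

\begin{lemma}\label{l:closed}
For fixed $n$, $r$, and $e_1,\ldots,e_r$, the set of
$(\pi_1,\ldots,\pi_r)\in S_n^r$ such that
$\pi_1^{e_1}\cdots\pi_r^{e_r}\in\cR$ is closed.
\end{lemma}

\begin{proof}
Let $\pi_{i,m}\to\pi_i$, where the $m$th word lies in $\cR$. Represent
$\pi_{i,m}$ as a piece of some $\om_{i,m}\in Q_n$, and divide it into $2r$ parts
by Lemma~\ref{l:cancel}. There are finitely many possibilities for the set of
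void parts and for the pairing of the other parts. Passing to a subsequence, we
may assume that these do not depend on $m$, and that $\om_{i,m}\to\om_i\in Q_n$.

By Lemma~\ref{l:compact}, along a further subsequence the parts of $\pi_{i,m}$
converge to consecutive pieces of $\om_i$. By (\ref{concat}), the product of
these limits equals $\pi_i$ modulo $\cR$. Limits of void pieces are void, and
limits of equal pieces are equal. So the word formed by the limiting parts is
trivial in $F$, and $\pi_1^{e_1}\cdots\pi_r^{e_r}\in\cR$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:main}]
The translation of pieces,
$\theta_h(\om[\al,\beta])=(T_{-h}\om)[\al+h,\beta+h]$, is jointly continuous in
$h$ and the piece, and maps $S_n$ into $S_{2n}$ for $|h|\le n$. It defines an
action of $\R$ on $F$ that preserves $\cR$. Consider the semidirect product
$$
\Ga=(F/\cR)\rtimes\R .
$$
We write its elements as $w\tau_h$, where $\tau_hw\tau_{-h}=\theta_hw$.

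Let $W_n$ be the compact metrizable space of expressions
$\pi_1^{e_1}\cdots\pi_n^{e_n}\tau_h$ with $\pi_i\in S_n$, $e_i=\pm1$, and
$|h|\le n$. Let $\Ga_n$ be its image in $\Ga$. By Lemma~\ref{l:closed} with
$r=2n$, the relation of having the same image is closed in $W_n\times W_n$. So
$\Ga_n$ is compact and metrizable in the quotient topology.

The sets $\Ga_n$ increase, since a word can be padded by void pieces, and they
exhaust $\Ga$. The inclusion $\Ga_n\to\Ga_{n+1}$, the multiplication
$\Ga_n\times\Ga_n\to\Ga_{2n}$, and the inversion $\Ga_n\to\Ga_{2n}$ are induced
by continuous maps of the spaces $W_n$, so they are continuous. By
Lemma~\ref{l:polish} of the Appendix, we may regard $\Ga$ as a subgroup of a
Polish group $G$, the inclusion being continuous on each $\Ga_n$.

Put $X_t=\om[0^+,t^+]\tau_t$ for $t\ge0$, and $X_t=\om[t^+,0^+]^{-1}\tau_t$ for
$t<0$. By Lemma~\ref{l:compact}, the paths of $X$ are right-continuous and have
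left limits. If $L=0$, a piece depends only on the locations of its cuts, so the
paths are continuous. By (\ref{concat}), for $s<t$,
$$
X_{s,t}=\tau_{-s}\,\om[s^+,t^+]\,\tau_t
=(T_s\om)[0^+,(t-s)^+]\,\tau_{t-s}.
$$
Thus $X_{s,t}=X_{0,t-s}\circ T_s$, and $X_{s,t}$ is a Borel function of the piece
$\om[s^+,t^+]$. So $X$ is a L\'evy process of the noise.

This Borel function is injective. Indeed, let $\om[s^+,t^+]$ and $\om'[s^+,t^+]$
be equal modulo $\cR$. Then some $\cut_C$, with $C$ as in the proof of
Lemma~\ref{l:cancel}, turns them into the same word with positive exponents.
Hence their restrictions to every cell agree, and they are equal by
Lemma~\ref{l:glue}. It follows that $X_{s,t}$ generates the same $\si$-field as
$\om[s^+,t^+]$, namely $\zeta(s,t)$.
\end{proof}

\noindent{\bf Remark.} For the process just constructed, the single increment
$X_{s,t}$ determines the whole path between $s$ and $t$.

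\subsection{Examples}

A linearizable noise satisfies condition (c) trivially. The noises of
Theorem~\ref{th:circle} satisfy it over the trivial $\si$-field. Here are two
examples in which the condition is checked directly.

\smallskip\noindent{\bf Example 1. The directed landscape.} A realization of the
directed landscape \cite{DOV22} is a continuous function
${\mathcal L}(x,s;y,t)$, $s<t$, such that
$$
{\mathcal L}(x,r;z,t)=\max_y\bigl({\mathcal L}(x,r;y,s)+{\mathcal L}(y,s;z,t)\bigr)
\qquad\text{for all }r<s<t.
$$
So two realizations coincide if they agree before some instant and agree after
it. Given an event $A$, choose compact sets of realizations $K_1\subset A$ and
$K_2\subset\Om\setminus A$ whose union $K$ has probability greater than
$1-\eps$. By compactness, there is $\de>0$ such that no point of $K_1$ agrees
with a point of $K_2$ on both sides of an interval $I$ of length at most $\de$.
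Let $A_I$ be the set of realizations that agree with some point of $K_1$ on both
sides of $I$. Then $A_I\in\zeta(\R\setminus I)$ and $A\cap K=A_I\cap K$.

By Theorem~\ref{th:main}, the noise of the directed landscape is generated by a
Brownian motion in $\Iso(\mathbb U)$. Himwich and Parekh \cite{HP24} proved that
this noise is black, so we obtain a second proof of Tsirelson's conjecture.

\smallskip\noindent{\bf Example 2. The noise of splitting.} Warren's noise
(\cite{Wa99}, see also \cite{Ts04}) consists of a Wiener process with independent
random signs attached to its local minima. Its Fock part is generated by the
Wiener process. Let $A$ be the event that the sign at the point of minimum over
$[0,1]$ is positive, and let $U$ be the measure-preserving involution that
reverses this sign.

If $\PP(K)>1/2$, then $K\cap UK$ has positive probability. Hence, for any $\de$,
so does its part on which the point of minimum lies in a suitable open interval
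$I$ of length $\de$. On this part $U$ does not affect the events of
$\zeta(\R\setminus I)\vee\fL$, but it exchanges $A$ with its complement. So
condition (c) fails, and this noise is not generated by a L\'evy process in any
Polish group.

\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

\subsection*{A. Averaging}
\addcontentsline{toc}{subsection}{A. Averaging}

\begin{lemma}\label{l:aver}
Let $Y$ solve {\rm(\ref{osc})}, let $u$ be a smooth function of period one, and
let $t>0$. Then $\E\,u(mY_t(x))\to\int_0^1u\si^{-2}dy$ as $m\to\infty$,
uniformly in $x$.
\end{lemma}

\begin{proof}
The process $y_s=mY_{s/m^2}$ satisfies
$dy=a\si(y)\,d\tilde B+m^{-1}b(y/m)\,ds$, where $\tilde B$ is a Wiener process.
Let $z$ solve $dz=a\si(z)\,d\tilde B$ with the same initial point. For fixed $S$,
Gronwall's lemma gives $\E|y_S-z_S|^2=O(m^{-2})$, uniformly in the initial point.

Modulo one, $z$ is a nondegenerate diffusion on the circle with invariant density
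$\si^{-2}$. So $\E\,u(z_S)\to\int_0^1u\si^{-2}dy$ as $S\to\infty$, uniformly in
the initial point. It remains to apply the Markov property of $Y$ at time
$t-S/m^2$, and to let first $m$ and then $S$ tend to infinity.
\end{proof}

\subsection*{B. Groups that are unions of compacta}
\addcontentsline{toc}{subsection}{B. Groups that are unions of compacta}

\begin{lemma}\label{l:polish}
Let a group $\Ga$ be the union of an increasing sequence of compact metrizable
spaces $\Ga_n$. Assume that the inclusions $\Ga_n\to\Ga_{n+1}$, the
multiplications $\Ga_n\times\Ga_n\to\Ga_{2n}$, and the inversions
$\Ga_n\to\Ga_{2n}$ are continuous. Then there is an injective homomorphism of
$\Ga$ into a Polish group that is continuous on each $\Ga_n$.
\end{lemma}

\begin{proof}
Give $\Ga$ the inductive limit topology; its points are closed. For increasing
sequences of compact Hausdorff spaces, the product of two inductive limits is the
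inductive limit of the products (see, e.g., \cite[Sect.~4]{GGH10}). So $\Ga$ is a
topological group.

By the Birkhoff--Kakutani construction, every $g\ne e$ is at positive distance
from $e$ in some continuous left-invariant pseudometric bounded by one. The space
$\Ga\setminus\{e\}$ is a countable union of second countable spaces, and hence is
Lindel\"of. So countably many of these pseudometrics suffice for all $g\ne e$,
and a weighted sum of them is a continuous left-invariant metric. The completion
of $\Ga$ in this metric is separable. Its isometry group, with the topology of
pointwise convergence, is Polish, and left translations give the required
homomorphism into it.
\end{proof}

\section*{Notation}
\addcontentsline{toc}{section}{Notation}
\begin{tabular}{ll}
$\zeta(A)$, $E_A$ & $\si$-field of a set $A\subset\R$ and its conditional expectation\\
$\cH_1$ & first chaos\\
$\fL$ & Fock part of a noise\\
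$\Pi$ & L\'evy measure\\
$N_n$, $P_n$ & dyadic number operator and projection onto its first level\\
$\HH$ & group of lifts of circle homeomorphisms\\
$\cS$, $\overline\cS$ & set of laws of the smooth flows (\ref{sde}) and its closure\\
$\mathbb U$ & Urysohn space\\
$\om[\al,\beta]$ & piece of a trajectory between two cuts
\end{tabular}

\end{document}
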